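\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\G}{\mathsf{G}}
\newcommand{\PP}{\mathsf{P}}
\newcommand{\N}{\mathsf{N}}
\newcommand{\K}{\mathsf{K}}
\newcommand{\Hh}{\mathsf{H}}
\newcommand{\ggo}{\mathfrak{g}}
\newcommand{\pg}{\mathfrak{p}}
\newcommand{\ngo}{\mathfrak{n}}
\newcommand{\hg}{\mathfrak{h}}
\newcommand{\kg}{\mathfrak{k}}
\newcommand{\ug}{\mathfrak{u}}
\newcommand{\bg}{\mathfrak{b}}
\newcommand{\mg}{\mathfrak{m}}
\newcommand{\lgo}{\mathfrak{l}}
\newcommand{\qg}{\mathfrak{q}}
\newcommand{\rg}{\mathfrak{r}}
\newcommand{\zg}{\mathfrak{z}}
\newcommand{\ve}{\mathcal{V}}
\newcommand{\ho}{\mathcal{H}}
\newcommand{\lca}{\mathcal{L}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\ric}{ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
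\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Iso}{Iso}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Span}{span}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{teointro}{Theorem}
\renewcommand{\theteointro}{\Alph{teointro}}
\newtheorem{assump}[teointro]{Assumption}
\numberwithin{equation}{section}

\begin{document}

\title{A short proof of the Alekseevskii conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short, self-contained proof of the theorem of B\"ohm and Lafuente that homogeneous Einstein manifolds with negative scalar curvature are diffeomorphic to Euclidean spaces. The maximum principle produces a convex function, Jacobi fields along its gradient lines show that a minimal parabolic subgroup is transitive, and a trace identity shows that its isotropy is maximal compact. We also recover their structure theorem for cocompact actions.
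\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

An Einstein metric is a Riemannian metric $g$ with $\ric(g)=\lambda g$ for a constant $\lambda$. We are concerned with the case $\lambda<0$, normalised throughout to $\lambda=-1$, on manifolds with many isometries. Our aim is a short proof of the following theorem of B\"ohm and Lafuente \cite{BL23}, which settled a conjecture of Alekseevskii from 1975 (\cite{Ale75}, \cite[7.57]{Bes87}).

\begin{teointro}[Alekseevskii conjecture]\label{thm_alek}
Let $(M^n,g)$ be a connected homogeneous Riemannian manifold with $\ric(g)=-g$. Then $M$ is diffeomorphic to $\RR^n$, and a solvable group of isometries acts transitively on it.
\end{teointro}

We know of two earlier proofs. The original one combines a structure theorem for cocompact actions with the Kirwan--Ness stratification of the space of Lie brackets \cite{Lau10}, with the structure theory of homogeneous Einstein spaces \cite{LL14,JP17,AL17}, and with results on solvmanifolds from \cite{Heb98,Jab15}. Recently Martinez Wagner \cite{MW26} deduced Theorem \ref{thm_alek} from a splitting theorem for cocompact actions, conjectured in \cite{BL25}. His theorem is stronger, and its proof starts from the structure results of \cite{BL23}.

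The proof below uses none of these results. Apart from linear algebra and basic Riemannian geometry, it quotes Bochner's formulae, the Ricci tensor of a homogeneous space, the strong maximum principle, Weyl's lemma, the Hahn--Banach theorem, and textbook Lie theory. It needs no reduction to the simply-connected case or to groups with finite centre.

As in \cite{BL23}, the starting point is a cocompact action which is not known to be transitive.

\begin{assump}\label{as_P}
The manifold $(M,g)$ is connected and complete with $\ric(g)=-g$, and $\PP\leq\Iso(M,g)$ is a closed, possibly disconnected, subgroup with $M/\PP$ compact. Moreover, $\ngo$ is an $\Ad(\PP)$-invariant nilpotent ideal of $\pg=\Lie(\PP)$ such that
\begin{enumerate}[(a)]
\item non-zero Killing fields in $\ngo$ have no zeros;
\item each $\Ad_p$, $p\in\PP$, has determinant $\pm1$ on $\pg/\ngo$.
\end{enumerate}
\end{assump}

By (a), the Killing fields in $\ngo$ span a subbundle $\ve\subset TM$. We set $\ho:=\ve^\perp$. The analytic part of the proof is the following version of \cite[Thm.~8.1]{BL23}.

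\begin{teointro}\label{thm_convex}
Under Assumption \ref{as_P}, the distribution $\ho$ is integrable. Moreover, there is a smooth function $\phi$ on $M$ whose gradient is $\PP$-invariant and of constant length, and whose Hessian is positive semi-definite with kernel $\ho$.
\end{teointro}

One further page gives the structure theorem of \cite{BL23}, which was stated there for non-unimodular groups acting with a single orbit type. It plays no role in our proof of Theorem \ref{thm_alek}.

\begin{teointro}\label{thm_leaves}
Let $(M,g)$ be connected and complete with $\ric(g)=-g$. Let $\G\leq \Iso(M,g)$ be closed and connected, with $M/\G$ compact and with non-trivial nilradical $\N$. Then $\N$ acts polarly, that is, the distribution normal to its orbits is integrable. The $\N$-orbits lie in the leaves of a foliation of dimension $\dim\N+1$, and these leaves are minimal, Einstein with constant $-1$, and pairwise locally isometric.
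\end{teointro}

\subsection{Proof outline of Theorem \ref{thm_convex}}

We compare two functions on $M$ which change by the same constants under $\PP$. The first is a weighted logarithmic volume $f$ of the Killing fields in $\ngo$. It satisfies $\Delta f\geq|\beta|^2$, where $\beta$ is a symmetric endomorphism of $TM$, positive on $\ve$ and zero on $\ho$. The second is a function $\phi$ for which $e^{-\phi}$ is harmonic. A few lines of computation give
\[
\big(\Delta-2\nabla_{\nabla\phi}\big)\big(f-\phi+\tfrac12|\nabla\phi|^2\big)\ \geq\ |\Hess\phi-\beta|^2 ,
\]
and the maximum principle forces $\Hess\phi=\beta$.

The function on the left is, in other notation, the one found by B\"ohm and Lafuente in \cite[\S8]{BL23}, and the weighted volume is also theirs. Our change is to work on $M$ itself. The harmonic function then replaces their modified Helmholtz decomposition, and Bochner's formulae replace O'Neill's. For a similar use of positive harmonic functions see \cite{LW10}. The weights are Lauret's \cite{Lau10}. We construct them directly by a nearest point argument, following the idea of Kempf \cite{Kem78}.

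\subsection{Proof outline of Theorem \ref{thm_alek}}

We apply Theorem \ref{thm_convex} to a minimal parabolic subgroup $\PP$ of the isometry group. A vector normal to a $\PP$-orbit extends to a parallel Jacobi field along a gradient line of $\phi$. Its inner product with any Killing field is an affine function of time which tends to zero, so it vanishes. Thus $\PP$ is transitive. Transitivity of such a subgroup is also the decisive step in \cite{BL23} (see also \cite{BL25}). The Jacobi field argument appears to be new. It replaces \cite[\S\S9--13]{BL23} and the structure theory used there.

It remains to show that the isotropy group in the identity component of $\PP$ is maximal compact. Here we follow the plan of Jablonski and Petersen \cite{JP17}: compact directions act skew-symmetrically on $\ngo$, and Bochner's formula then makes them vanish. They obtain the skew-symmetry from \cite{LL14} and invariant theory. We obtain it by tracing the Einstein equation against a single sum of commutators, a device which goes back to Heber \cite{Heb98}.

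\subsection{Organisation of the article}

After some formulae in \S\ref{sec_killing}, we study $f$ in \S\ref{sec_volume} and prove Theorem \ref{thm_convex} in \S\ref{sec_convex}. Theorem \ref{thm_alek} is proved in \S\ref{sec_parabolic} and \S\ref{sec_alek}, and Theorem \ref{thm_leaves} in \S\ref{sec_leaves}. The harmonic function and the weights are constructed in Appendices \ref{app_harmonic} and \ref{app_weights}.

\subsection{Notation}

We write $\la\cdot,\cdot\ra$ for $g$, and $\Delta=\tr\Hess$. Endomorphisms carry the inner product $\la E,E'\ra=\tr E^tE'$. The Lie algebra of a group of isometries is regarded as an algebra of Killing fields, with the bracket of vector fields. Thus $\Ad_pX=p_*X$ and $|\Ad_pX|_{px}=|X|_x$. Closed subgroups of $\Iso(M,g)$ act properly, and in particular with compact isotropy groups.

\section{Killing fields}\label{sec_killing}

For Killing fields $X,Y,Y'$ on any Riemannian manifold we have (see \cite[7.27]{Bes87} for the second formula)
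\begin{align}
X\la Y,Y'\ra&=\la[X,Y],Y'\ra+\la Y,[X,Y']\ra,\label{eqn_killing}\\
2\la\nabla_XY,Y'\ra&=\la[X,Y],Y'\ra+\la[X,Y'],Y\ra+\la X,[Y,Y']\ra,\label{eqn_koszul}\\
\tfrac12\Delta|X|^2&=|\nabla X|^2-\ric(X,X).\label{eqn_bochner}
\end{align}

\begin{lemma}\label{lem_free}
Let $\ric(g)=-g$, and let $\G\leq\Iso(M,g)$ be closed and connected with $M/\G$ compact. If $X\in\ggo$ is tangent to a compact subgroup of $\G$ and $\ad_\ggo X$ is nilpotent, then $X=0$.
\end{lemma}

\begin{proof}
The operator $\ad_\ggo X$ is both semisimple and nilpotent, so $X$ is central. Hence $|X|^2$ is $\G$-invariant and attains its maximum. By \eqref{eqn_bochner} the maximum is zero.
\end{proof}

Next, let $\G/\Hh$ be a Riemannian homogeneous space with reductive decomposition $\ggo=\hg\oplus\mg$. Let $\{E_i\}$ be an orthonormal basis of $\mg$, let $\mathrm B$ be the Killing form of $\ggo$, and define $W\in\mg$ by $\la W,X\ra=\tr\ad X$. By \cite[7.38]{Bes87}, for $X\in\mg$ we have at the base point
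\begin{equation}\label{eqn_besse}
\ric(X,X)=\tfrac14\sum_{i,j}\la[E_i,E_j],X\ra^2-\tfrac12\sum_i|[X,E_i]|^2-\tfrac12\mathrm B(X,X)-\la[W,X],X\ra .
\end{equation}
For a left-invariant metric on a nilpotent group, with Lie algebra $\ngo$ and bracket $\mu$, the last two terms vanish. Its Ricci endomorphism $R$ therefore satisfies
\begin{equation}\label{eqn_nil}
\tr RQ=\tfrac14\la\tau(Q)\mu,\mu\ra\qquad\text{for all symmetric }Q\in\End(\ngo).
\end{equation}
Here $\tau(Q)\mu:=Q\mu(\cdot,\cdot)-\mu(Q\cdot,\cdot)-\mu(\cdot,Q\cdot)$ is the natural representation of $\mathfrak{gl}(\ngo)$ on $\ngo^*\otimes\ngo^*\otimes\ngo$. Note that $\tau(Q^t)=\tau(Q)^t$, and that $\tau(Q)\mu=0$ if and only if $Q$ is a derivation.

\section{The weighted volume of the \texorpdfstring{$\N$}{N}-orbits}\label{sec_volume}

In this section and the next we work under Assumption \ref{as_P}. Let $\N\leq\PP$ be the connected subgroup with Lie algebra $\ngo$. Its orbits are tangent to $\ve$ and are locally isometric to left-invariant metrics on $\N$. We set
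\[
\delta(p):=\big|\det\Ad_p|_\pg\big|=\big|\det\Ad_p|_\ngo\big|,\qquad p\in\PP,
\]
so that $\delta=1$ on $\N$. Evaluation of Killing fields gives a map into the open cone of inner products on $\ngo$,
\[
h:M\to\mathrm{Sym}^2_+(\ngo^*),\qquad h_x(X,Y):=\la X,Y\ra_x .
\]

Fix $x\in M$. We identify $\ngo$ with $\ve_x$, and we use $h_x$ to identify symmetric bilinear forms on $\ngo$ with symmetric endomorphisms. Let $\{v_\alpha\}$ be an orthonormal basis of $\ho_x$. Let $R$ be the Ricci endomorphism of the orbit $\N\cdot x$ at $x$. Define symmetric endomorphisms $L_v$, for $v\in T_xM$, and $\Omega\geq0$ of $\ngo$ by
\[
\la L_vX,X\ra:=\la\nabla_vX,X\ra,\qquad \la\Omega X,X\ra:=\sum_{\alpha,\alpha'}\la\nabla_{v_\alpha}X,v_{\alpha'}\ra^2 .
\]
Thus $dh(v)=2L_v$. For sections $v,v'$ of $\ho$ we have $\la[v,v'],X\ra=-2\la\nabla_vX,v'\ra$, so $\ho$ is integrable if and only if $\Omega\equiv0$.

\begin{lemma}\label{lem_laplace}
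Let $F$ be a smooth function on $\mathrm{Sym}^2_+(\ngo^*)$ such that $F\circ h$ is $\N$-invariant. Define a symmetric $E\in\End(\ngo)$ by $\frac{d}{dt}\big|_0F(e^{2tL})=\tr EL$ for all symmetric $L$. Then, at $x$, we have $d(F\circ h)(v)=\tr EL_v$ and
\[
\Delta(F\circ h)=\tr E(\Id+R+\Omega)+\sum_\alpha\tfrac{d^2}{dt^2}\big|_0F(e^{2tL_{v_\alpha}}).
\]
\end{lemma}

\begin{proof}
We have $2\,dF(L)=\tr EL$, which gives the first formula. For $X,Y\in\ngo$ and $v\in\ho_x$,
\[
\la\nabla_vX,Y\ra-\la\nabla_vY,X\ra=\la[X,Y],v\ra=0 .
\]
So the $\ve$-component of $\nabla_vX$ is $L_vX$. Splitting the skew-symmetric map $\nabla X$ into blocks gives
\[
|\nabla X|^2=|\nabla^\ve X|^2+2\sum_\alpha|L_{v_\alpha}X|^2+\la\Omega X,X\ra ,
\]
where the superscript $\ve$ refers to the intrinsic geometry of the orbit. Subtracting \eqref{eqn_bochner} on the orbit from \eqref{eqn_bochner} on $M$ yields
\[
(\Delta-\Delta^\ve)h=2(\Id+R+\Omega)+4\sum_\alpha L_{v_\alpha}^2 .
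\]
Since $\Delta^\ve(F\circ h)=0$, the chain rule gives
\[
\Delta(F\circ h)=dF\big((\Delta-\Delta^\ve)h\big)+\sum_\alpha d^2F(2L_{v_\alpha},2L_{v_\alpha}).
\]
Finally, $\frac{d^2}{dt^2}\big|_0F(e^{2tL})=dF(4L^2)+d^2F(2L,2L)$.
\end{proof}

To choose $F$ we use the following algebraic fact, which is proved in Appendix \ref{app_weights}.

\begin{proposition}\label{prop_weights}
A real nilpotent Lie algebra $\ngo$ has a basis $X_1,\dots,X_m$ and weights $w_1,\dots,w_m>0$ such that the subspaces $\ngo^a:=\Span\{X_i:w_i\geq a\}$, $a\in\RR$, have the following properties:
\begin{enumerate}[(i)]
\item $[\ngo^a,\ngo^b]\subset\ngo^{a+b}$;
\item $\sum w_i^2=\sum w_i$;
\item each $\varphi\in\Aut(\ngo)$ preserves every $\ngo^a$, and
$\int_0^\infty\log\big|\det\varphi|_{\ngo^a}\big|\,da=\log|\det\varphi|$.
\end{enumerate}
\end{proposition}

Let $\omega_a$ be the wedge product of those $X_i$ with $w_i\geq a$, the empty product being $1$. Let $\pi_a$ be the orthogonal projection of $T_xM$ onto $\ngo^a\subset\ve_x$. We define
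\[
f(x):=\int_0^\infty\log|\omega_a|_{h_x}\,da,\qquad \beta_x:=\int_0^\infty\pi_a\,da\ \in\End(T_xM).
\]
Both integrals are finite sums. Gram--Schmidt, in order of decreasing weight, replaces $\{X_i\}$ by an $h_x$-orthonormal basis with the same weights and the same subspaces $\ngo^a$. In this basis $\beta X_i=w_iX_i$. So $\beta$ is positive definite on $\ve$, it vanishes on $\ho$, and $|\beta|^2=\tr\beta=\sum w_i$ is constant.

\begin{lemma}\label{lem_f}
We have $f(px)=f(x)-\log\delta(p)$ for $p\in\PP$, and
\[
df(v)=\tr\beta L_v,\qquad \Delta f\geq|\beta|^2 .
\]
Equality implies that $\Omega=0$, that $\tr\beta R=0$, and that $\beta$ is a derivation of $\ngo$.
\end{lemma}

\begin{proof}
The first claim follows from (iii), since $|\omega_a|_{px}=|\Ad_p^{-1}\omega_a|_x$. In particular $f$ is $\N$-invariant. For the inner product $e^{2tL}$, the logarithmic length of $\omega_a$ is $\log|e^{tL}\omega_a|$. Its derivative at $t=0$ is $\tr\pi_aL$. It is convex in $t$, because $|e^{tL}\omega_a|^2$ is a sum of exponentials with positive coefficients. So Lemma \ref{lem_laplace} applies with $E=\beta$. It gives $df(v)=\tr\beta L_v$ and
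\[
\Delta f\geq\tr\beta+\tr\beta R+\tr\beta\Omega .
\]
The last term is non-negative and vanishes only if $\Omega=0$. In the orthonormal basis above, \eqref{eqn_nil} and (i) give
\[
\tr\beta R=\tfrac14\sum_{i,j,k}(w_k-w_i-w_j)\la[X_i,X_j],X_k\ra^2\geq0,
\]
with equality only if $\beta$ is a derivation.
\end{proof}

\section{Proof of Theorem \ref{thm_convex}: a convex function}\label{sec_convex}

By Proposition \ref{prop_harmonic} there is a smooth function $\phi$ on $M$ with
\begin{equation}\label{eqn_phi}
\Delta\phi=|\nabla\phi|^2,\qquad \phi(px)=\phi(x)-\log\delta(p),\quad p\in\PP .
\end{equation}
Its gradient $Z:=\nabla\phi$ is $\PP$-invariant. Hence $[Y,Z]=0$, that is,
\begin{equation}\label{eqn_commute}
\nabla_ZY=\nabla_YZ\qquad\text{for all }Y\in\pg .
\end{equation}
Theorem \ref{thm_convex} is contained in the following statement.

\begin{proposition}\label{prop_rigid}
We have $\Hess\phi=\beta$ and $|Z|^2=\tr\beta$, the function $f-\phi$ is constant, and equality holds in Lemma \ref{lem_f}.
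\end{proposition}

\begin{proof}
Consider the operator $\lca u:=\Delta u-2\la Z,\nabla u\ra$. By \eqref{eqn_phi}, $\lca\phi=-|Z|^2$. Bochner's formula
\[
\tfrac12\Delta|Z|^2=|\Hess\phi|^2+\la Z,\nabla\Delta\phi\ra+\ric(Z,Z)
\]
and \eqref{eqn_phi} give $\lca(\frac12|Z|^2)=|\Hess\phi|^2-|Z|^2$. By \eqref{eqn_commute}, $\la L_ZX,X\ra=\Hess\phi(X,X)$ for $X\in\ngo$. So Lemma \ref{lem_f} gives $\lca f=\Delta f-2\la\beta,\Hess\phi\ra$. Altogether,
\[
\lca\big(f-\phi+\tfrac12|Z|^2\big)=|\Hess\phi-\beta|^2+\big(\Delta f-|\beta|^2\big)\geq0 .
\]
The function $f-\phi+\frac12|Z|^2$ is $\PP$-invariant, so it attains its maximum. By the strong maximum principle it is constant, and both terms on the right vanish. Finally, $|Z|^2=\Delta\phi=\tr\beta$ is constant, and therefore so is $f-\phi$.
\end{proof}

\section{A minimal parabolic subgroup is transitive}\label{sec_parabolic}

In this section and the next, $(M,g)$ is as in Theorem \ref{thm_alek}. Let $\G$ be the identity component of $\Iso(M,g)$, and let $\ggo=\lgo\ltimes\rg$ be a Levi decomposition. The ideal $[\ggo,\rg]$ acts trivially in every irreducible finite-dimensional representation of $\ggo$ \cite[Ch.~I, \S5.3]{Bou}.

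Let $\qg\subset\lgo$ be a minimal parabolic subalgebra, and let $\ngo_\lgo\subset\qg$ be the sum of the positive restricted root spaces. (If $\lgo$ is compact, then $\qg=\lgo$ and $\ngo_\lgo=0$.) We use the following standard facts \cite[Ch.~VI, \S\S4--5 and Ch.~VII, \S7]{Kna02}. The normaliser of $\qg$ in $\Int(\lgo)$ is cocompact and has Lie algebra $\qg$. The subalgebra $\ngo_\lgo$ is the orthogonal space of $\qg$ for the Killing form of $\lgo$, and it acts nilpotently in every finite-dimensional representation of $\lgo$. The quotient $\qg/\ngo_\lgo$ has an $\ad$-invariant inner product. We set
\[
\pg:=\qg\oplus\rg,\qquad \ngo:=\ngo_\lgo\oplus[\ggo,\rg],\qquad \PP:=N_\G(\pg).
\]

\begin{lemma}\label{lem_P}
The group $\PP$ has Lie algebra $\pg$, and $(\PP,\ngo)$ satisfies Assumption \ref{as_P}. Moreover, $\pg/\ngo$ has an $\ad$-invariant inner product, and $\ggo/\pg$ embeds $\PP$-equivariantly in $\ngo^*$.
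\end{lemma}

\begin{proof}
We have $\ggo/[\ggo,\rg]=\lgo\oplus\zg$ with $\zg$ central. The group $\G$ acts trivially on $\zg$, and it acts on $\lgo$ through a surjection onto $\Int(\lgo)$. The subgroup $\PP$ is the preimage of the normaliser of $\qg$. So it is closed and cocompact with Lie algebra $\pg$, it preserves $\ngo$, and $M/\PP$ is compact.

Each $X\in\ngo$ acts nilpotently on the composition factors of the $\ggo$-module $\ggo$, so $\ad_\ggo X$ is nilpotent. Thus $\ngo$ is nilpotent, and (a) follows from Lemma \ref{lem_free}. Next, $\pg/\ngo=\qg/\ngo_\lgo\oplus\zg$ has an $\ad$-invariant inner product. The Killing form of $\lgo$ induces a non-degenerate $\PP$-invariant form on $\qg/\ngo_\lgo$, which gives (b). It also identifies $\ggo/\pg=\lgo/\qg$ with the dual of $\ngo_\lgo=\ngo/[\ggo,\rg]$.
\end{proof}

The main result of this section is the following.

\begin{proposition}\label{prop_transitive}
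The identity component $\PP_0$ of $\PP$ acts transitively on $M$.
\end{proposition}

\begin{proof}
It suffices to show that every orbit is open. So let $v\in T_xM$ be orthogonal to $\PP_0\cdot x$; we show that $v=0$. Since $Z=\nabla\phi$ has constant length, its integral curves are complete geodesics. Let $\gamma$ be the one with $\gamma(0)=x$. By \eqref{eqn_commute} and Proposition \ref{prop_rigid}, every $Y\in\pg$ satisfies $Y'=\beta Y$ along $\gamma$.

Solve $J'=-\beta J$ along $\gamma$ with $J(0)=v$. Then $\la J,Y\ra'=0$ for all $Y\in\pg$, so $J$ stays orthogonal to the $\PP$-orbits. In particular $J\in\ho$, so $\beta J=0$ and $J$ is parallel. Now $J'=0=\nabla_JZ$, so $J$ is invariant under the flow of $Z$. It is therefore the variation field of a family of geodesics, that is, a Jacobi field. Any $X\in\ggo$ is also a Jacobi field along $\gamma$, and the symmetry of the Jacobi operator gives
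\[
\la X,J\ra''=\la X'',J\ra=\la X,J''\ra=0 .
\]
Thus $\la X,J\ra$ is an affine function of $t$.

We claim that it tends to zero as $t\to\infty$. Write $\gamma(t)=p_tx_t$, with $p_t\in\PP$ and with $x_t$ in a fixed compact set. Choose a norm on $\ggo$ with $|X|_{x_t}\leq\|X\|$ for all $X$ and $t$. Let $\varepsilon>0$ be a lower bound for the weights. For $Y\in\ngo$ and $t\geq0$, the equation $Y'=\beta Y$ gives
\[
e^{\varepsilon t}\,|Y|_x\leq|Y|_{\gamma(t)}\leq\|\Ad_{p_t}^{-1}Y\| .
\]
Hence $\Ad_{p_t}\to0$ on $\ngo$. By duality and Lemma \ref{lem_P}, $\Ad_{p_t}^{-1}\to0$ on $\ggo/\pg$. Since $J$ is orthogonal to $\pg$,
\[
|\la X,J(t)\ra|\leq|v|\,\inf_{Y\in\pg}|X-Y|_{\gamma(t)}\leq|v|\,\dist\big(\Ad_{p_t}^{-1}X,\pg\big)\longrightarrow0 .
\]
This proves the claim. An affine function tending to zero vanishes, so $\la X,v\ra=0$ for all $X\in\ggo$. As $\G$ is transitive, $v=0$.
\end{proof}

\section{Proof of Theorem \ref{thm_alek}: the isotropy is maximal compact}\label{sec_alek}

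Fix $o\in M$ and write $M=\PP_0/\Hh$, where $\Hh$ is the compact isotropy group at $o$. We set
\[
\ug:=\{Y\in\pg:Y_o\in\ho_o\}\supset\hg,\qquad\text{so that}\qquad \pg=\ug\oplus\ngo .
\]
For $Y,Y'\in\ug$ and $X\in\ngo$, formula \eqref{eqn_koszul} gives $\la[Y,Y'],X\ra=2\la\nabla_YX,Y'\ra$ at $o$. This vanishes because $\Omega=0$. So $\ug$ is a subalgebra, isomorphic to $\pg/\ngo$, and we fix an $\ad$-invariant inner product $(\cdot,\cdot)$ on it. For $Y\in\ug$ let
\[
D_Y:=\ad Y|_\ngo,\qquad S_Y:=D_Y+D_Y^t,
\]
where the transpose is taken with respect to $h_o$. By \eqref{eqn_killing}, $S_Y=0$ for $Y\in\hg$.

\begin{lemma}\label{lem_normal}
We have $[S_Y,D_{Y'}]=0$ for all $Y,Y'\in\ug$. In particular, each $D_Y$ is normal, and $S_Y=0$ for $Y\in[\ug,\ug]$.
\end{lemma}

\begin{proof}
Let $\bg$ be an $\Ad(\Hh)$-invariant complement of $\hg$ in $\ug$, and let $\{E_j\}$ be a basis of $\bg$ which is orthonormal at $o$. We apply \eqref{eqn_besse} to $\mg=\bg\oplus\ngo$ and $X\in\ngo$. Here $\mathrm B(X,X)=0$, $W\in\bg$ and $[\bg,\bg]\subset\ug$, so the Einstein equation gives
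\begin{equation}\label{eqn_vertical}
-\Id=R+\tfrac12\sum_j[D_{E_j},D_{E_j}^t]-\tfrac12S_W\qquad\text{on }\ngo .
\end{equation}
Let $\{Y_r\}$ be a $(\cdot,\cdot)$-orthonormal basis of $\ug$, and set $C_r:=D_{Y_r}$. We trace \eqref{eqn_vertical} against the symmetric endomorphism
\[
Q:=\sum_r[C_r,C_r^t].
\]
Clearly $\tr Q=0$. Since each $C_r$ is a derivation, \eqref{eqn_nil} gives $\tr RQ=\frac14\sum_r|\tau(C_r^t)\mu|^2\geq0$.

Now let $D=D_Y$ and $S=S_Y$ for some $Y\in\ug$. Then $[D,C_r]=\sum_s\kappa_{rs}C_s$ with $(\kappa_{rs})$ skew-symmetric. Hence
\begin{equation}\label{eqn_casimir}
\sum_r\sigma([D,C_r],C_r)=0\quad\text{for every symmetric bilinear form $\sigma$ on }\End(\ngo).
\end{equation}
For $\sigma=\la\cdot,\cdot\ra$ this says $\tr DQ=0$. In particular $\tr S_WQ=0$. The adjoint of $[D,\cdot\,]$ is $[D^t,\cdot\,]$, so $\sigma=\la\,\cdot\,,[S,\cdot\,]\ra$ is symmetric as well. Writing $D^t=S-D$ and using \eqref{eqn_casimir} for this form, we get
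\[
\tr[D,D^t]Q=\sum_r\Big(|[D^t,C_r]|^2-|[D,C_r]|^2\Big)=\sum_r|[S,C_r]|^2 .
\]
Thus \eqref{eqn_vertical} yields $0\geq\sum_{j,r}|[S_{E_j},C_r]|^2$, which proves the first claim. Transposing, $S_Y$ also commutes with $D_{Y'}^t$. So $D_Y$ is normal, and $[D_Y,D_{Y'}]$ equals the commutator of the skew-symmetric parts, which is skew-symmetric.
\end{proof}

\begin{lemma}\label{lem_skew}
If $Y\in\ug$ and $S_Y=0$, then $Y\in\hg$.
\end{lemma}

\begin{proof}
The subspace $\kg:=\{Y\in\ug:S_Y=0\}$ contains $[\ug,\ug]$, so it is an ideal of $\ug$. Let $\{Y_r\}$ now be a $(\cdot,\cdot)$-orthonormal basis of $\kg$, and consider the function $\rho:=\frac12\sum_r|Y_r|^2$ on $M$. By \eqref{eqn_killing} and the invariance of $(\cdot,\cdot)$, we have $Y\rho\equiv0$ for $Y\in\ug$. For $X\in\ngo$, \eqref{eqn_killing} and $\ug\perp\ngo$ give at $o$
\[
X\rho=0,\qquad XX\rho=\sum_r|[X,Y_r]|^2 .
\]
So $o$ is a critical point of $\rho$, and $\Delta\rho(o)=\sum_r|D_{Y_r}|^2$.

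On the other hand, since $D_{Y_r}$ is skew-symmetric, \eqref{eqn_koszul} gives $\la\nabla_XY_r,X'\ra=-\la D_{Y_r}X,X'\ra$ at $o$ for $X,X'\in\ngo$. Thus $|\nabla Y_r|^2\geq|D_{Y_r}|^2$ at $o$, and \eqref{eqn_bochner} yields
\[
\Delta\rho(o)\geq\sum_r|D_{Y_r}|^2+2\rho(o).
\]
Hence $\rho(o)=0$, that is, $\kg\subset\hg$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_alek}]
By the Cartan--Malcev--Iwasawa theorem \cite[Ch.~XV, Thm.~3.1]{Hoc65}, the compact subgroup $\Hh$ of the connected Lie group $\PP_0$ lies in a connected compact subgroup $\K$ such that $\PP_0/\K$ is diffeomorphic to a Euclidean space.

Let $Y+X\in\Lie(\K)$, with $Y\in\ug$ and $X\in\ngo$. The eigenvalues of $\ad(Y+X)|_\ngo$ are purely imaginary. They coincide with those of $D_Y$, because $\ad X$ acts trivially on the successive quotients of the lower central series of $\ngo$. Being normal, $D_Y$ is therefore skew-symmetric, and $Y\in\hg$ by Lemma \ref{lem_skew}. Then $X\in\Lie(\K)\cap\ngo$, so $X=0$ by Lemma \ref{lem_free}. It follows that $\K=\Hh$, and $M=\PP_0/\K$ is diffeomorphic to $\RR^n$.

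Finally, $\ug=[\ug,\ug]\oplus\zg(\ug)$, and $[\ug,\ug]\subset\hg$ by Lemmas \ref{lem_normal} and \ref{lem_skew}. So the solvable ideal $\zg(\ug)\oplus\ngo$ of $\pg$ spans $T_oM$. Being an ideal, it spans every tangent space, and the corresponding subgroup is transitive.
\end{proof}

\section{Proof of Theorem \ref{thm_leaves}: the Einstein leaves}\label{sec_leaves}

Let $\G$ be as in Theorem \ref{thm_leaves}, and let $\ngo$ be the nilradical of $\ggo$. Assumption \ref{as_P} holds for $\PP=\G$. Indeed, (a) follows from Lemma \ref{lem_free}, and (b) holds because $\G$ is connected and $\ggo/\ngo$ is reductive. So $\N$ acts polarly by Theorem \ref{thm_convex}. The next lemma corresponds to \cite[\S9]{BL23}.

\begin{lemma}\label{lem_soliton}
We have $R=\beta-\Id$. For $v\in\ho$, the endomorphism $L_v$ is a derivation of $\ngo$ with $\tr L_v=\la Z,v\ra$.
\end{lemma}

\begin{proof}
For an inner product $k$ on $\ngo$ let $F(k):=\frac18|\mu|_k^2+\log|X_1\wedge\dots\wedge X_m|_k$. Then $F\circ h-f$ is $\G$-invariant, and
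\[
F(e^{2tL})=\tfrac18|e^{t\tau(L)}\mu|^2+t\,\tr L+\text{const}.
\]
By \eqref{eqn_nil}, Lemma \ref{lem_laplace} applies with $E=R+\Id$. Proposition \ref{prop_rigid} gives $\Omega=0$ and $\Delta f=|\beta|^2=\la R+\Id,\beta\ra$. Hence
\[
\Delta(F\circ h-f)=|R+\Id-\beta|^2+\tfrac12\sum_\alpha|\tau(L_{v_\alpha})\mu|^2 .
\]
By the strong maximum principle, $F\circ h-f$ is constant and the right-hand side vanishes. Now $|\mu|_h^2=-4\tr R$ and $f-\phi$ are constant, so $\log|X_1\wedge\dots\wedge X_m|-\phi$ is constant. Differentiating gives the last claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_leaves}]
The field $Z$ is orthogonal to $\ve$, commutes with $\ngo$, and has $|Z|^2=\tr\beta>0$. So $\ve\oplus\RR Z$ is integrable of rank $\dim\N+1$. By Lemma \ref{lem_soliton} the $\N$-orbits have mean curvature vector $-Z$. Since also $\nabla_ZZ=0$, the leaves are minimal.

Let $\gamma$ be the integral curve of $Z$ through $x$. Since $L_Z=\beta$, the curve $h_{\gamma(t)}$ solves the autonomous equation $h'=2h(\beta\,\cdot,\cdot)$, in which $\beta$ is the endomorphism determined by $h$. So does $h_x(e^{t\beta_x}\cdot,e^{t\beta_x}\cdot)$, because an orthonormal eigenbasis of $\beta_x$ remains orthogonal for these inner products. Hence the two curves agree. In the local coordinates $(t,y)\mapsto y\cdot\gamma(t)$, $y\in\N$, the leaf therefore has the metric $|Z|^2dt^2+h_x(e^{t\beta_x}\cdot,e^{t\beta_x}\cdot)$.

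As $\beta_x$ is a derivation, this is a left-invariant metric on a group with Lie algebra $\RR A\ltimes\ngo$, where $\ad A|_\ngo=\beta_x$, $A\perp\ngo$ and $|A|^2=\tr\beta$. For this group $W=A$. Since $\tr(\beta\ad X)=0$ for $X\in\ngo$, formula \eqref{eqn_besse} gives
\[
\ric(X,X)=\la(R-\beta)X,X\ra=-|X|^2,\qquad \ric(A,X)=0,\qquad \ric(A,A)=-|\beta|^2=-|A|^2 .
\]
So the leaves are Einstein with constant $-1$.

Up to isometry, this model depends only on the $\Aut(\ngo)$-orbit of $h_x$. That orbit does not change along $\N$-orbits. Nor does it change along curves tangent to $\ho$, because the $L_v$ are derivations. Since $M$ is connected, all leaves are locally isometric.
\end{proof}

\appendix

\section{An equivariant harmonic function}\label{app_harmonic}

The following argument is the Hahn--Banach construction of harmonic measures for foliations \cite{Gar83,Can03}, adapted to a group action.

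\begin{proposition}\label{prop_harmonic}
Let $M$ be connected, let $\PP\leq\Iso(M,g)$ be closed with $M/\PP$ compact, and set $\delta(p)=|\det\Ad_p|$. Then there is a harmonic function $u>0$ on $M$ with $u\circ p=\delta(p)\,u$ for all $p\in\PP$. Consequently $\phi:=-\log u$ satisfies \eqref{eqn_phi}.
\end{proposition}

\begin{proof}
Let $V$ be the space of smooth $\PP$-invariant functions, with the supremum norm. Each of them attains a maximum, so the subspace $\Delta V$ is disjoint from the open convex cone of positive functions in $V$. By the Hahn--Banach theorem there is a continuous functional $\ell$ on $V$ which vanishes on $\Delta V$ and is positive on this cone.

For $\psi\in C_c^\infty(M)$ set $\bar\psi(x):=\int_\PP\psi(px)\,dp$, where $dp$ is a right Haar measure. Since the action is proper, $\bar\psi\in V$. Moreover,
\[
\overline{\Delta\psi}=\Delta\bar\psi,\qquad \overline{\psi\circ p}=\delta(p)^{-1}\bar\psi .
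\]
Thus $\psi\mapsto\ell(\bar\psi)$ is a non-negative harmonic distribution. It is non-zero, because $\bar\psi>0$ for a suitable $\psi$. By Weyl's lemma it is given by a smooth harmonic function $u\geq0$, and $u>0$ by the strong maximum principle. The second identity above gives $u\circ p^{-1}=\delta(p)^{-1}u$.
\end{proof}

\section{The weights of a nilpotent Lie algebra}\label{app_weights}

Here we prove Proposition \ref{prop_weights}. A basis $\{X_i\}$ of $\ngo$ and a vector $w\in\RR^m$ define a \emph{filtration} $\ngo^a=\Span\{X_i:w_i\geq a\}$, $a\in\RR$. We say that the basis is \emph{adapted} to it. Any two filtrations have a common adapted basis, since any two flags do. If $c_{ij}^k$ are the structure constants of the basis, then (i) holds if and only if $w$ lies in the closed convex cone
\[
\{w\in\RR^m:\ w_k\geq w_i+w_j\ \text{ whenever }c_{ij}^k\neq0\}.
\]

\subsection*{The optimal filtration}
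Only finitely many such cones occur. So among all filtrations satisfying (i) there is one which minimises $\sum(w_i-1)^2$. It is unique: in a common adapted basis, two minimisers would minimise the same strictly convex function on the same convex cone. It is therefore invariant under $\Aut(\ngo)$. In particular, each $\ngo^a$ is an ideal.

Take any basis adapted to this filtration. Call $(i,j,k)$ \emph{tight} if $c_{ij}^k\neq0$ and $w_k=w_i+w_j$. Comparing $w$ with $w+t\eta$ for small $t>0$ shows that, for $\eta\in\RR^m$,
\begin{equation}\label{eqn_firstorder}
\eta_k\geq\eta_i+\eta_j\ \text{ for all tight }(i,j,k)\qquad\Longrightarrow\qquad\sum_i(w_i-1)\eta_i\geq0 .
\end{equation}
The choice $\eta=\pm w$ gives (ii).

\subsection*{The weights are positive}
We use the weight filtration of a nilpotent operator, as in \cite[\S1.6]{Del80}. Let $\ngo^{>a}:=\bigcup_{b>a}\ngo^b$, and suppose that $\ngo^{>0}\neq\ngo$. Since $\ngo/\ngo^{>0}$ is nilpotent, there is $X\notin\ngo^{>0}$ with $[X,\ngo]\subset\ngo^{>0}$. Then $\ad X$ induces a nilpotent derivation $e$ of the graded Lie algebra $\gr\ngo=\bigoplus_a\ngo^a/\ngo^{>a}$. It preserves each summand, and it vanishes on those with $a\leq0$.

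Choose an adapted basis with $X_1=X$ which projects to a Jordan basis for $e$ in each summand. Then $w_1\leq0$. The non-zero structure constants of $\gr\ngo$ are the $c_{ij}^k$ with $(i,j,k)$ tight. To the members of each Jordan chain $v,ev,\dots,e^lv$ assign the numbers $\eta_i=-l,-l+2,\dots,l$. Then $\eta_1=0$, and $\sum(w_i-1)\eta_i=0$ because $w$ is constant on each chain.

The operators $e$ and $\operatorname{diag}(\eta)$ are the raising operator and the Cartan element of a representation of $\mathfrak{sl}_2(\RR)$ on $\gr\ngo$. The bracket of $\gr\ngo$, viewed as a tensor, is annihilated by $e$. So it is a sum of highest weight vectors, and these have non-negative weight. This means that $\eta_k\geq\eta_i+\eta_j$ for all tight triples.

Now change $\eta_1$ from $0$ to $2$. By skew-symmetry in $i,j$, we only need to recheck tight triples $(1,j,k)$. For these, $w_k=w_1+w_j\leq w_j$, while $w_k\geq w_j$ because $\ngo^{w_j}$ is an ideal. So $w_k=w_j$, and $c_{1j}^k$ is a non-zero matrix entry of $e$. Hence $j,k\neq1$ and $\eta_k=\eta_j+2$, as required. But now $\sum(w_i-1)\eta_i=2(w_1-1)<0$, contradicting \eqref{eqn_firstorder}.

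\subsection*{The determinant identity}
Let $\varphi\in\Aut(\ngo)$. Write $\ngo=\bigoplus_sV_s$, where $V_s$ is the real form of the sum of the generalised eigenspaces of $\varphi$ with eigenvalues of modulus $e^s$. Then $[V_s,V_{s'}]\subset V_{s+s'}$. Since $\varphi$ preserves the filtration, there is an adapted basis with $X_i\in V_{s_i}$. Applying \eqref{eqn_firstorder} to $\eta=\pm(s_1,\dots,s_m)$, and using $w_i>0$, we obtain
\[
\int_0^\infty\log\big|\det\varphi|_{\ngo^a}\big|\,da=\sum_iw_is_i=\sum_is_i=\log|\det\varphi| .
\]
This proves (iii) and completes the proof of Proposition \ref{prop_weights}.\qed

\end{document}
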